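\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\Spec}{Spec}

\title[The fibration method over global function fields]{Split values of linear forms and the fibration method over global function fields}
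\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the fibration theorem for rational points over every global function field, for fibrations over $\PP^1$ whose non-split fibres lie over rational points and whose smooth fibres satisfy the Hasse principle and weak approximation. The number of non-split fibres, the characteristic, the genus and the constant field are arbitrary. In particular, the Colliot-Th\'el\`ene--Sansuc conjecture holds in positive characteristic for conic bundle surfaces with rational degenerate fibres.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a global function field of characteristic $p$. By a \emph{fibration} we mean a morphism $\pi:X\to\PP^1_K$ such that $X$ and the generic fibre are smooth, proper and geometrically integral, and every fibre meets the smooth locus of $\pi$. The last condition holds whenever $\pi$ has a section over $\overline K$, for instance when the generic fibre is separably rationally connected \cite{dJS}. A fibre is \emph{split} if it contains a non-empty geometrically integral open subscheme. A class in $\Br(X)$ is \emph{vertical} if it comes from the Brauer group of the function field of $\PP^1_K$.

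We prove the following.

\begin{theorem}[Fibration theorem]\label{main}
Let $\pi:X\to\PP^1_K$ be a fibration whose non-split fibres all lie over points of $\PP^1(K)$. There is a finite group $\cB_0\subset\Br(X)$ of vertical classes such that every adelic point of $X$ orthogonal to $\cB_0$ is a limit of adelic points of smooth fibres $X_t$, $t\in\PP^1(K)$.

If all but finitely many of these fibres satisfy the Hasse principle and weak approximation, then
\[
\overline{X(K)}=X(\A_K)^{\Br}=X(\A_K)^{\cB_0}.
\]
\end{theorem}

It rests on an arithmetic statement about linear forms.

\begin{theorem}[Split values of linear forms]\label{split}
Let $S_0$ be a finite set of places of $K$, let $v_0\in S_0$, and let $\cO_{S_0}$ be the ring of $S_0$-integers. For $1\le i\le r$ let $L_i/K$ be a finite Galois extension unramified outside $S_0$, and let
\[
\psi_i(x,y)=b_i(x-\theta_iy),
\]
where $b_i\in\cO_{S_0}^\times$ and the $\theta_i\in\cO_{S_0}$ are distinct. For $v\in S_0$ let $u_v\in K_v^2$ be such that each $\psi_i(u_v)$ is a non-zero norm from $L_i\otimes K_v$. Then there exist $u\in\cO_{S_0}^2$, and $c\in K_{v_0}^\times$ which is a norm from every $L_i\otimes K_{v_0}$, such that:
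\begin{enumerate}
\item $u$ is arbitrarily close to $u_v$ for $v\in S_0\setminus\{v_0\}$, and $cu$ is arbitrarily close to $u_{v_0}$;
\item for each $i$, every prime of $\cO_{S_0}$ dividing $\psi_i(u)$ splits completely in $L_i$.
\end{enumerate}
\end{theorem}

Colliot-Th\'el\`ene and Sansuc conjectured that the rational points of a geometrically rational surface over a number field are dense in its Brauer--Manin set. Fibrations with many non-split fibres were first treated under Schinzel's hypothesis \cite{CS,CSS}. Over $\mathbb Q$, with the non-split fibres over rational points, unconditional results are due to Browning, Matthiesen and Skorobogatov \cite{BMS}, to Harpaz, Skorobogatov and Wittenberg \cite{HSW}, and to Harpaz and Wittenberg \cite{HW} together with Matthiesen \cite{Ma}. All of them depend on the work of Green, Tao and Ziegler \cite{GT,GTZ}, which Kai has carried over to number fields \cite{Kai2}. Theorem \ref{split} is a function field counterpart, for rational points and Galois extensions, of Conjecture 9.1 of \cite{HW}.

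The conjecture in positive characteristic is discussed by Boughattas \cite{Bo}. Local-global results for rational points are known there for some varieties of low degree, see \cite{CSD,Ti}, and much more is known for zero-cycles, see \cite{TX}. We have found no result in the literature that proves the conjecture for conic bundles over a global function field with arbitrarily many non-split fibres.

The difficulty is analytic. The theorems of L\^e \cite{Le} and Kai \cite{Kai1} produce translation-invariant patterns of primes, and do not allow a different condition on each form. Meilin \cite{Me}, extending work of Bienvenu and L\^e \cite{BL}, counts prime values of linear systems over $\F_p[x]$ whose complexity is below $p/2$. In our setting that would bound $r$ in terms of $p$. We need all $r$, all $K$, and splitting conditions in extensions that may be non-abelian or wildly ramified.

Here are two consequences of our theorems.

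\begin{corollary}\label{conic}
Let $X$ be a smooth, proper, geometrically integral $K$-variety with a morphism to $\PP^1_K$ whose generic fibre is a product of Severi--Brauer varieties and smooth quadrics of positive dimension. Suppose that the non-split fibres lie over points of $\PP^1(K)$. Then $X(K)$ is dense in $X(\A_K)^{\Br}$. If $X(K)\ne\emptyset$, then weak approximation holds outside a finite set of places, and $X(K)$ is Zariski dense.
\end{corollary}

For example, this covers the smooth conic bundles given by
\[
y^2-az^2=b\prod_{i=1}^{2m}(t-\theta_i)\quad(p\ne2),\qquad
y^2+yz+az^2=b\prod_{i=1}^{2m}(t-\theta_i)\quad(p=2),
\]
for all $m$, all $a,b\in K^\times$ and all distinct $\theta_i\in K$.

\begin{corollary}\label{norms}
Let $L_1,\dots,L_r$ be cyclic extensions of $K$, let $b_i\in K^\times$, and let $\theta_i\in K$ be distinct. The Hasse principle holds for the system
\[
b_i(x-\theta_iy)=N_{L_i/K}(z_i)\neq0,\qquad 1\le i\le r.
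\]
\end{corollary}

We do not treat non-split fibres over closed points of higher degree, nor Brauer--Manin obstructions on the smooth fibres themselves.

\section{Overview of the paper}

Sections \ref{notations} and \ref{auxiliary} contain the notation, the results that we quote, and three preparatory lemmas.

In Section \ref{uniform} we construct a weight $f$ supported on elements whose prime factors all split in a given extension, and a sieve majorant $\nu$ for it. An element of the support of $f$ has one large prime factor and an arbitrary squarefree product of small split primes. The large prime makes $f$ easy to majorize. The small primes let us apply the Daboussi--K\'atai argument \cite{Ka}, which Frantzikinakis and Host \cite{FH} used for the Gowers norms of bounded multiplicative functions on $\mathbb Z$.

We show by induction on the degree that $f-\nu$ is orthogonal to all polynomial phases $e(P)$, including non-classical ones. The step compares $P(ab)$ with $P(a'b)$ through the bias of the multilinear form attached to $P$, as is done for the M\"obius function in \cite{BL,Me}. To do this in every characteristic, we regard multilinear forms modulo biased ones as a module over $K\otimes_{\F_p}\cdots\otimes_{\F_p}K$. The required statement then follows from Chevalley's theorem on constructible sets (Lemma \ref{rigid}).

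In Section \ref{values} we deduce Theorem \ref{split} from a relative counting lemma. In Section \ref{points} we deduce Theorem \ref{main}, along the lines of \cite{HW}. Our Brauer classes may have order divisible by $p$, so we include a proof of the case of Harari's formal lemma \cite{Ha} that we need.

\section{Notations}\label{notations}

For a place $v$ we write $\cO_v$ for the ring of integers of $K_v$, $\mathfrak m_v$ for its maximal ideal, and $|v|$ for the size of the residue field. Haar measure is normalized by $\vol(\cO_v)=1$. We put $K_S=\prod_{v\in S}K_v$ and $e(x)=e^{2\pi ix}$.

Until the end of Section \ref{values} we fix the data of Theorem \ref{split}. After adding a form with trivial extension we may assume $r\ge2$. The letter $L$ stands for any one of the $L_i$. The letters $S,S',T$ stand for finite sets of places containing $S_0$.

We write $\eps(S)$ for a quantity that depends only on $S$ and the fixed data, and tends to $0$ as $S$ increases to the set of all places. It may change from line to line. The notation $o(1)$ refers to $n\to\infty$.

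Fix $\varpi\in K_{v_0}^\times$ with $|\varpi|_{v_0}>1$ which is an $[L_i:K]$-th power for every $i$. It acts on $K_S$ through the coordinate $v_0$. Put $N_n=|\varpi|_{v_0}^n$. For a divisor $D$ define the finite $\F_p$-vector space
\[
H_n(D)=\{x\in K^\times:\operatorname{div}(x)+D-nv_0(\varpi)\,v_0\ge0\}\cup\{0\}.
\]

\begin{definition}[Boxes]
An \emph{$S$-lattice} is a subgroup $\Lambda=\prod_{v\in S}\mathfrak m_v^{e_v}$ of $K_S$. An \emph{$S$-box} for $L$ is a coset $\Omega=\xi+\Lambda$ with $e_v>v(\xi_v)$ for all $v\in S$, all of whose elements are norms from $L\otimes K_S$. Its \emph{divisor} is $D=-\sum e_vv$. We put
\[
B_n(\Omega)=\cO_S\cap\varpi^n\Omega .
\]
\end{definition}

We can write $\Omega=\xi U$, where $U$ is an open subgroup of $\prod_{v\in S}(1+\mathfrak m_v)$. Then $U$ and $\varpi^{-j}\Omega$ are also $S$-boxes. By Riemann--Roch, for large $n$ the set $B_n(\Omega)$ is a coset of $H_n(D)$, and
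\begin{equation}\label{RR}
|B_n(\Omega)|=c_0N_n\vol(\Omega),
\end{equation}
with $c_0$ depending only on $K$. Moreover, it is exactly equidistributed modulo every ideal of $\cO_S$ of norm at most $N_n^{2/3}$. The same holds for any coset of an $S$-lattice.

\begin{definition}[Gowers norms]
Let $Z$ be a coset of a finite $\F_p$-vector space $G$, and let $g:Z\to\mathbb C$. With $\mathcal C$ denoting complex conjugation,
\[
\|g\|_{U^k(Z)}^{2^k}=\E_{x\in Z,\ h\in G^k}\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}g(x+\omega\cdot h).
\]
\end{definition}

\begin{definition}[Polynomials and bias]
Put $\Delta_hP(x)=P(x+h)-P(x)$. A function $P:Z\to\mathbb R/\mathbb Z$ is a \emph{polynomial of degree at most $k$} if
\[
d^kP(h_1,\dots,h_k)=\Delta_{h_1}\cdots\Delta_{h_k}P(x)
\]
does not depend on $x$. For $k\ge1$, $d^kP$ is then a multilinear form on $G^k$ with values in $\frac1p\mathbb Z/\mathbb Z\cong\F_p$. The \emph{bias} of a multilinear form $Q$ is $\bias(Q)=\E\, e(Q(h_1,\dots,h_k))$.
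\end{definition}

\begin{definition}[Cut norm]
For a real function $g$ on a product $V_1\times\dots\times V_r$ of finite sets, $\|g\|_{\rm cut}$ is the maximum of $|\E\, g\,1_{A_1}\cdots1_{A_r}|$ over all sets $A_l$ such that $1_{A_l}$ does not depend on the $l$-th coordinate.
\end{definition}

\section{Auxiliary results}\label{auxiliary}

The first four statements are quoted from the literature.

\begin{lemma}[Lovett \cite{Lo}]\label{lovett}
For multilinear forms $Q,Q'$ on $G^k$ we have
\[
\bias(Q+Q')\ge\bias(Q)\bias(Q').
\]
The bias is non-negative, and it does not decrease when the variables are restricted to subspaces.
\end{lemma}

The last sentence follows at once from the fact that, for each $l$, the bias is the probability that $Q$ vanishes identically in the $l$-th variable.

\begin{theorem}[Inverse theorem, Tao--Ziegler \cite{TZ}]\label{inverse}
For all $p$, $k$ and $\delta>0$ there is $c>0$ with the following property. If $|g|\le1$ and $\|g\|_{U^{k+1}(Z)}\ge\delta$, then $|\E_Z\, g\,e(P)|\ge c$ for some polynomial $P$ of degree at most $k$.
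\end{theorem}

\begin{theorem}[Dense model, {\cite[Corollary 4.4]{DK}}]\label{dense}
For all $s\ge2$ and $\delta>0$ there is $\eta>0$ with the following property. If $g$ is a real function on a finite abelian group, $|g|\le\nu$ and $\|\nu-1\|_{U^{2s}}\le\eta$, then $\|g-\tilde g\|_{U^s}\le\delta$ for some $\tilde g$ with $|\tilde g|\le1$.
\end{theorem}

\begin{theorem}[Counting lemma, {\cite[Theorem 2.17]{CFZ}}]\label{counting}
Let $\mathcal H$ be an $r$-uniform hypergraph on a finite set $J$, and let $\delta>0$. There is $\eta>0$ with the following property. Let $(V_j)_{j\in J}$ be finite non-empty sets. For each edge $E$ let $g_E,\tilde g_E,\nu_E$ be functions on $\prod_{j\in E}V_j$ with
\[
0\le g_E\le\nu_E,\qquad 0\le\tilde g_E\le1,\qquad \|g_E-\tilde g_E\|_{\rm cut}\le\eta .
\]
Suppose that for all exponents $n_{E,\omega}\in\{0,1\}$,
\begin{equation}\label{blowup}
\Big|\E_{x^{(0)},x^{(1)}}\prod_{E\in\mathcal H}\ \prod_{\omega\in\{0,1\}^E}\nu_E\big((x_j^{(\omega_j)})_{j\in E}\big)^{n_{E,\omega}}-1\Big|\le\eta .
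\end{equation}
Then $|\E\prod_Eg_E-\E\prod_E\tilde g_E|\le\delta$.
\end{theorem}

In \cite{CFZ} condition \eqref{blowup} is stated with $o(1)$ along a sequence. The form above follows by considering a sequence of counterexamples.

\begin{lemma}\label{phase}
Let $P$ be a polynomial of degree at most $k$ on $Z$, with $k\ge1$, and put $\beta=\bias(d^kP)$. For every $g:Z\to\mathbb C$,
\[
|\E\, e(P)|^{2^k}\le\beta,\qquad
\beta\,|\E\, g\,e(P)|\le\|g\|_{U^k},\qquad
|\E\, g\,e(P)|\le\|g\|_{U^{k+1}} .
\]
\end{lemma}

\begin{proof}
The first and third bounds follow from $\|e(P)\|_{U^k}^{2^k}=\beta$ and $\|g\,e(P)\|_{U^{k+1}}=\|g\|_{U^{k+1}}$. For the second, note that
\[
\prod_{\omega\ne0}\mathcal C^{|\omega|}e(-P(x+\omega\cdot h))=e(P(x))\,e(\pm d^kP(h)).
\]
Multiply by $g(x)$, average, and apply the Gowers--Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{cut}
Let $Z$ be a coset of $G$, and let $W_1,\dots,W_r$ be subgroups of $G$ of index at most $M$, with $r\ge2$. Suppose that $z_l(x_l)$ is uniformly distributed on a coset of $W_l$ as $x_l$ runs over $V_l$, and that $z_1+\dots+z_r\in Z$. Then every real function $g$ on $Z$ satisfies
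\[
\|g(z_1+\dots+z_r)\|_{\rm cut}\le M\|g\|_{U^r(Z)} .
\]
\end{lemma}

\begin{proof}
By $r$ applications of Cauchy--Schwarz, the $2^r$-th power of the left side is at most $\E\prod_\omega g(z+\omega\cdot w)$, where $z$ runs over a coset of $\sum W_l$ and $w_l$ runs over $W_l$. Detect these $r+1$ conditions by characters. This gives at most $M^{r+1}$ averages over $Z\times G^r$, each twisted by a character. The character can be absorbed into the factors at $z,z+w_1,\dots,z+w_r$. Characters do not change the $U^r$ norm, so each average is at most $\|g\|_{U^r}^{2^r}$.
\end{proof}

Put $M_T=\prod_{v\in T}(1-|v|^{-1})$. It matters below that the constant in the next lemma depends on neither $T$ nor the box.

\begin{lemma}[Split primes in a box]\label{pnt}
There is $\kappa=\kappa(L/K)>0$ with the following property. For every $T$-box $\Omega$, the proportion of $x\in B_n(\Omega)$ for which $x\cO_T$ is a prime that splits completely in $L$ is $(\kappa+o(1))/(M_T\log N_n)$.
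\end{lemma}

\begin{proof}
Write $\Omega=\xi U$, and let $m$ be the index of $U$ in $\prod_{v\in T}\cO_v^\times$. Let $I$ be the quotient of the idele class group $C_K$ by $U\prod_{v\notin T}\cO_v^\times$. A superscript $1$ denotes the classes of absolute value one. The only constant in $U$ is $1$. Hence $|I^1|/m$ depends only on $K$, and the elements $x$ in question correspond bijectively to the completely split primes whose class in $I$ is that of $(\varpi^n\xi)^{-1}$. These primes have norm $Y=N_n\prod_{v\in T}|\xi_v|_v$.

The idele $\varpi^n\xi$ is a norm from $L$, so $Y$ is a power of the size $q_L$ of the constant field of $L$. There are $(1+o(1))Y\log q_L/\log Y$ primes of $L$ of norm $Y$, and they are equidistributed among the ray classes of that norm to any fixed modulus \cite[Chapter 9]{Ro}. Their norms to $K$ are therefore equidistributed in a coset of the image of $N_{L/K}C_L^1$ in $I^1$, and this coset contains our class.

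The group $U\prod_{v\notin T}\cO_v^\times$ consists of norms. So this image has index $[C_K^1:N_{L/K}C_L^1]$ in $I^1$, which depends only on $L/K$. All but $O(Y^{1/2})$ of the primes of $L$ of norm $Y$ lie over completely split primes, $[L:K]$ of them over each. The count is thus $(\kappa_1+o(1))Y/(m\log Y)$, with $\kappa_1=\kappa_1(L/K)>0$. By \eqref{RR}, $|B_n(\Omega)|=c_0YM_T/m$, and the lemma follows.
\end{proof}

\section{The split weights are Gowers uniform}\label{uniform}

For $v\notin S_0$ let $A_v=\cO_v\setminus\mathfrak m_v^2$ if $v$ splits completely in $L$, and let $A_v=\cO_v^\times$ otherwise. Put $\rho_v=1_{A_v}/\vol(A_v)$.

Fix a smooth real function $F$ supported in $[-1,1]$ with $F(0)=1$. Put $c_F=\int_0^\infty F'(x)^2dx$ and $R=N_n^{\gamma}$, where $\gamma=4^{-r-1}$. Let $c_K$ be the residue of $\zeta_K$ at $1$.

\begin{definition}[The weights]
For $S\subset T$ and $x\in\cO_S$ put
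\begin{align*}
f^{S,T}(x)&=\frac{M_T\log N_n}{\kappa}\,1_{\{x\cO_T\text{ is a prime split completely in }L\}}\prod_{v\in T\setminus S}\rho_v(x),\\
\nu^{S,T}(x)&=\frac{c_KM_T\log R}{c_F}\Big(\sum_{\mathfrak d\mid x\cO_T}\mu(\mathfrak d)F\Big(\frac{\log|\mathfrak d|}{\log R}\Big)\Big)^2\prod_{v\in T\setminus S}\rho_v(x).
\end{align*}
Both depend on $n$. A subscript $i$ indicates that $L=L_i$.
\end{definition}

If $f^{S,T}(x)\ne0$, then every prime of $\cO_S$ dividing $x$ splits completely in $L$.

Let $\Omega$ be an $S$-box and let $S\subset S'\subset T$. The set $\Omega\times\prod_{v\in S'\setminus S}A_v$ consists of local norms. It is therefore a finite disjoint union of $S'$-boxes $\Omega'$, and we can make their divisors smaller than any given divisor supported on $S'$. Let $c_{\Omega'}$ be the proportion of its volume taken up by $\Omega'$, so that $\sum c_{\Omega'}=1$. By \eqref{RR}, for $g\in\{f,\nu\}$, any function $\Phi$ and large $n$,
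\begin{equation}\label{refine}
\E_{B_n(\Omega)}\,g^{S,T}\Phi=\sum_{\Omega'}c_{\Omega'}\,\E_{B_n(\Omega')}\,g^{S',T}\Phi .
\end{equation}

\begin{lemma}\label{sieve}
There are a constant $C\ge1$ and finite sets $T_n$, increasing to the set of all places, such that $f^S=f^{S,T_n}$ and $\nu^S=\nu^{S,T_n}$ have the following properties.
\begin{enumerate}
\item For every $S$ and every $S$-box $\Omega$, we have $\E_{B_n(\Omega)}f^S\to1$, and $f^S\le C\nu^S$ on $B_n(\Omega)$ for large $n$.
\item Let $\phi_1,\dots,\phi_m$ be non-zero, pairwise non-proportional linear forms on $K^d$, with $m\le4^r$. Let $S$ be large enough in terms of the forms, and let $\Xi\subset K_S^d$ be a product of cosets of $S$-lattices. Then for all indices $i_1,\dots,i_m$,
\[
\limsup_{n\to\infty}\Big|\E_{u\in\cO_S^d\cap\varpi^n\Xi}\prod_{l=1}^m\nu^S_{i_l}(\phi_l(u))-1\Big|\ll\sum_{v\notin S}|v|^{-2},
\]
where the implied constant is independent of $S$ and $\Xi$.
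\end{enumerate}
\end{lemma}

\begin{proof}
There are only countably many choices of $S$, $\Omega$, $\Xi$ and the forms. By a diagonal argument it suffices to prove both statements for a fixed $T\supset S$, with constants independent of $T$.

The limit in (1) follows from \eqref{refine} with $S'=T$ and Lemma \ref{pnt}. If $x\in B_n(\Omega)$ and $f^{S,T}(x)\ne0$, then $x\cO_T$ is a prime of norm $\gg_{T,\Omega}N_n$. For large $n$ this exceeds $R$, so the divisor sum in $\nu^{S,T}(x)$ is $1$. The ratio of the two weights is then $c_F/(\kappa c_K\gamma)$. This proves (1).

Part (2) is the Goldston--Y{\i}ld{\i}r{\i}m computation, in the form of \cite[Appendix D]{GT}. Take $S$ so large that, for $v\notin S$ and $u$ uniform in $\cO_v^d$, the values $\phi_l(u)$ are uniform in $\cO_v$ and pairwise independent. Expand the squares. The moduli that occur have norm $O_T(R^{2m})=O_T(N_n^{1/2})$. So the average over $u$ of each term is exactly a product of local densities.

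Let $v\in T\setminus S$. The function $\rho_v-1$ has mean zero and is $O(|v|^{-1}+1_{\mathfrak m_v})$. Hence $v$ contributes a factor $1+O(|v|^{-2})$.

For the places outside $T$, write $e^xF(x)=\int\widehat F(\tau)e^{-ix\tau}d\tau$, where $\widehat F$ is a Schwartz function. Then
\[
F\Big(\frac{\log|\mathfrak d|}{\log R}\Big)=\int\widehat F(\tau)|\mathfrak d|^{-s}d\tau,\qquad s=\frac{1+i\tau}{\log R}.
\]
The sum over the $2m$ divisors becomes the integral of an Euler product $\prod_{v\notin T}E_v$ against $\prod_l\widehat F(\tau_l)\widehat F(\tau_l')$, where
\[
E_v=1-\sum_{l=1}^m\big(|v|^{-1-s_l}+|v|^{-1-s_l'}-|v|^{-1-s_l-s_l'}\big)+O(|v|^{-2}).
\]
If $\zeta_T$ is the zeta function of $\cO_T$, this gives
\[
\prod_{v\notin T}E_v=\Big(1+O\Big(\sum_{v\notin T}|v|^{-2}\Big)\Big)\prod_{l=1}^m\frac{\zeta_T(1+s_l+s_l')}{\zeta_T(1+s_l)\zeta_T(1+s_l')}.
\]
The product is $(\log R)^{O(1)}$, so we may restrict to $|\tau_l|,|\tau'_l|\le(\log R)^{1/2}$. In that range $\zeta_T(1+s)=(1+o(1))c_KM_T/s$, and the $l$-th ratio equals
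\[
\frac{1+o(1)}{c_KM_T\log R}\cdot\frac{(1+i\tau_l)(1+i\tau_l')}{2+i\tau_l+i\tau_l'}.
\]
The integral of the last fraction against $\widehat F(\tau_l)\widehat F(\tau_l')$ converges absolutely and equals $c_F$. These factors cancel the normalization of $\nu$, which proves (2).
\end{proof}

Expanding the Gowers norm and applying (2), we get for every $S$-box $\Omega$
\begin{equation}\label{nu}
\limsup_{n\to\infty}\|\nu^S-1\|_{U^k(B_n(\Omega))}\le\eps(S)\qquad(k\le2r).
\end{equation}
Letting $S'$ grow in \eqref{refine}, we see that $\E_{B_n(\Omega)}\nu^S\to1$ for every $S$ and $\Omega$.

Next we use the small prime factors. Fix an $S$-box $\Omega=\xi U$, and put
\[
\cA_j=\{a\in B_j(U):a\cO_S\text{ is a prime split completely in }L\}.
\]
These primes have norm $N_j$, and distinct elements of $\bigcup_j\cA_j$ generate distinct primes. By Lemma \ref{pnt}, $|\cA_j|\asymp N_j/j$ for large $j$. Multiplication by $a\in\cA_j$ is a bijection from $B_n(\varpi^{-j}\Omega)$ onto $B_n(\Omega)\cap a\cO_S$.

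Let $\cF$ be a non-principal ultrafilter on the integers $n\geq 1$.

\begin{lemma}[A weighted Daboussi--K\'atai criterion]\label{katai}
Let $\Phi_n$ be $1$-bounded functions on $B_n(\Omega)$. Suppose that there are $k$ and $j_0$ such that, for every $j\ge j_0$ and $a\in\cA_j$,
\begin{equation}\label{offdiag}
\lim_{\cF}\ \E_{b\in B_n(\varpi^{-j}\Omega)}\,\nu^S(b)\Phi_n(ab)\overline{\Phi_n(a'b)}=0
\end{equation}
for all but at most $k$ elements $a'\in\cA_j$. Then $\lim_\cF\E_{B_n(\Omega)}\,g\Phi_n=0$ for $g=f^S$ and for $g=\nu^S$.
\end{lemma}

\begin{proof}
Fix $j_1>j_0$. Put $\cA=\bigcup_{j_0\le j\le j_1}\cA_j$ and $\Sigma=\sum_{j_0\le j\le j_1}|\cA_j|/(N_j+1)$. Then $\Sigma\to\infty$ as $j_1\to\infty$.

Apply \eqref{refine} with $S'$ containing the primes generated by $\cA$, and recall that both weights have mean $1+o(1)$ on every box. It follows that, under the weight $g$, the events $a\mid x$ are asymptotically independent, with probability $1/(N_j+1)$ for $a\in\cA_j$. The number of these events that occur has limiting mean $\Sigma$ and limiting variance at most $\Sigma$. By Cauchy--Schwarz,
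\[
\E\, g\Phi_n=\frac1\Sigma\sum_{a\in\cA}\E\, g(x)\Phi_n(x)1_{a\mid x}+O(\Sigma^{-1/2})+o(1).
\]
Once $T_n$ contains the prime $a\cO_S$, the definition of the weights gives $g(ab)=g(b)1_{a\nmid b}$. So for $a\in\cA_j$,
\[
\E\, g(x)\Phi_n(x)1_{a\mid x}=N_j^{-1}\,\E_{b\in B_n(\varpi^{-j}\Omega)}\,g(b)\Phi_n(ab)+O(N_j^{-2})+o(1).
\]
By Cauchy--Schwarz, the bound $g\le C\nu^S$ and the hypothesis,
\[
\lim_\cF\Big|\E_b\,g(b)\sum_{a\in\cA_j}\Phi_n(ab)\Big|^2\le C\lim_\cF\E_b\,\nu^S(b)\Big|\sum_{a\in\cA_j}\Phi_n(ab)\Big|^2\le Ck|\cA_j|.
\]
The series $\sum_jN_j^{-1}|\cA_j|^{1/2}$ and $\sum_jN_j^{-2}|\cA_j|$ converge. Hence $\lim_\cF\E\, g\Phi_n=O(\Sigma^{-1/2})$, with a constant independent of $j_1$. Let $j_1\to\infty$.
\end{proof}

The following module is used to verify \eqref{offdiag} for polynomial phases.

\begin{definition}[Germs of multilinear forms]
Fix $k\ge1$. A \emph{germ} is a sequence of $\F_p$-multilinear forms $Q_n:H_n(D)^k\to\F_p$, defined for large $n$, where the divisor $D$ is independent of $n$. We identify a germ with its restrictions to smaller divisors. A germ is \emph{biased} if
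\[
\lim_\cF\bias\big(Q_n|_{H_n(D')^k}\big)>0
\]
for some $D'\le D$.
\end{definition}

For $c\in K$ we have $cH_n(D')\subset H_n(D)$ for all $n$, as soon as $D'$ is small enough. So the germs form a module over the ring $K^{\otimes k}=K\otimes_{\F_p}\cdots\otimes_{\F_p}K$, by
\[
\big((c_1\otimes\dots\otimes c_k)Q\big)_n(h_1,\dots,h_k)=Q_n(c_1h_1,\dots,c_kh_k).
\]
By Lemma \ref{lovett} the biased germs form a submodule. Let $\mathcal M_k$ be the quotient.

\begin{lemma}\label{rigid}
Let $Q\in\mathcal M_k$ be non-zero. For all large $j$ and all $a\in\cA_j$, at most $k$ elements $a'\in\cA_j$ satisfy $a^{\otimes k}Q=a'^{\otimes k}Q$.
\end{lemma}

\begin{proof}
The annihilator of $Q$ is a proper ideal of $K^{\otimes k}$, so it lies in a maximal ideal. Let $\sigma_1,\dots,\sigma_k$ be the $k$ embeddings of $K$ into the residue field. The relation $a^{\otimes k}Q=a'^{\otimes k}Q$ implies
\[
\sigma_1(a)\cdots\sigma_k(a)=\sigma_1(a')\cdots\sigma_k(a').
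\]
Let $\mathcal R$ be the ring generated by $\sigma_1(\cO_S),\dots,\sigma_k(\cO_S)$. It is a finitely generated domain, and $\sigma_1$ induces a dominant morphism $\Spec\mathcal R\to\Spec\cO_S$ of finite type. By Chevalley's theorem, its image misses only finitely many primes.

So for large $j$ there is a prime $\mathfrak P$ of $\mathcal R$ containing $\sigma_1(a)$. It then contains $\sigma_l(a')$ for some $l$. Since $a'\cO_S$ is maximal, it is one of the $k$ ideals $\sigma_l^{-1}(\mathfrak P)\cap\cO_S$.
\end{proof}

\begin{theorem}[Gowers uniformity]\label{gowers}
For $1\le k\le r$ and every $S$-box $\Omega$,
\[
\limsup_{n\to\infty}\|f^S-1\|_{U^k(B_n(\Omega))}\le\eps(S).
\]
\end{theorem}

\begin{proof}
The case $k=1$ is Lemma \ref{sieve}(1). Assume the statement for some $k<r$. We first show that for \emph{every} $S$, every $S$-box $\Omega$ and all polynomials $P_n$ of degree at most $k$ on $B_n(\Omega)$,
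\begin{equation}\label{orth}
\E_{B_n(\Omega)}(f^S-\nu^S)\,e(P_n)\to0 .
\end{equation}
It is enough to prove this along an arbitrary non-principal ultrafilter $\cF$. Let $Q$ be the germ $(d^kP_n)$.

Suppose first that $Q$ is biased, with limiting bias $\beta>0$ on $H_n(D')^k$. Let $S'\supset S$ contain the support of $D'$, and use \eqref{refine} with boxes $\Omega'$ whose divisors are at most $D'$. On each of them the limiting bias is at least $\beta$. By Lemma \ref{phase}, the induction hypothesis and \eqref{nu},
\[
\lim_\cF\big|\E_{B_n(\Omega')}(f^{S'}-\nu^{S'})e(P_n)\big|\le\beta^{-1}\eps(S').
\]
So the left side of \eqref{orth} has limit at most $\beta^{-1}\eps(S')$ in absolute value. As $\beta$ does not depend on $S'$, the limit is $0$.

Suppose now that $Q\ne0$ in $\mathcal M_k$. Let $a,a'\in\cA_j$ satisfy $a^{\otimes k}Q\ne a'^{\otimes k}Q$, and put
\[
P_n'(b)=P_n(ab)-P_n(a'b),\qquad b\in B_n(\varpi^{-j}\Omega).
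\]
The germ $(d^kP'_n)=(a^{\otimes k}-a'^{\otimes k})Q$ is not biased. Use \eqref{refine} to decompose $\varpi^{-j}\Omega$ into $S'$-boxes. On each of them, Lemma \ref{phase} and \eqref{nu} give
\[
\lim_\cF\E\, e(P'_n)=0,\qquad \lim_\cF\big|\E\,(\nu^{S'}-1)e(P'_n)\big|\le\eps(S').
\]
Letting $S'$ grow, we obtain \eqref{offdiag} for $\Phi_n=e(P_n)$. By Lemma \ref{rigid} the hypothesis of Lemma \ref{katai} holds, and \eqref{orth} follows in this case too.

We can now complete the induction. Fix $\delta>0$, and suppose that $\|f^S-1\|_{U^{k+1}(B_n(\Omega))}\ge\delta$ for infinitely many $n$. The function $g=(f^S-1)/(C+1)$ is majorized by $(C\nu^S+1)/(C+1)$. Let $c$ be the constant given by Theorem \ref{inverse} for $\delta/(2C+2)$. If $S$ is large in terms of $\delta$, then \eqref{nu} and Theorem \ref{dense} provide, for large $n$, a $1$-bounded $\tilde g$ with
\[
\|g-\tilde g\|_{U^{k+1}}\le\min\{\delta/(2C+2),\,c/2\}.
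\]
By Theorem \ref{inverse} and Lemma \ref{phase}, for infinitely many $n$ there is a polynomial $P_n$ of degree at most $k$ with $|\E\,(f^S-1)e(P_n)|\ge c/2$.

On the other hand, \eqref{orth}, \eqref{nu} and Lemma \ref{phase} bound the upper limit of this correlation by $\eps(S)$. This is a contradiction once $S$ is large in terms of $\delta$. None of the conditions on $S$ involves $\Omega$, so the theorem holds for $k+1$.
\end{proof}

\section{Split values of linear forms}\label{values}

\begin{proof}[Proof of Theorem \ref{split}]
Let $S\supset S_0$ be large, and put $u_v=(1,0)$ for $v\in S\setminus S_0$. At these places $\psi_i(u_v)=b_i$ is a unit, hence a local norm. Let $\Lambda$ be an $S$-lattice, and put
\[
\Xi=(u_v)_{v\in S}+\Lambda^2,\qquad \Omega_i=\psi_i(\Xi).
\]
Take $\Lambda$ so small that each $\Omega_i$ is an $S$-box for $L_i$, that $\Xi$ is integral at the places of $S\setminus S_0$, and that $\Xi$ gives the required approximation at $S_0$.

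Put $V_0=\cO_S^2\cap\varpi^n\Xi$. It suffices to show that
\begin{equation}\label{positive}
\E_{u\in V_0}\prod_{i=1}^rf_i^S(\psi_i(u))>0
\end{equation}
for some $n$. Indeed, any $u$ that contributes lies in $\cO_{S_0}^2$, and each $\psi_i(u)$ is a unit at $S\setminus S_0$. So $u$ and $c=\varpi^{-n}$ satisfy the theorem.

Put $H=\cO_S\cap\varpi^n\Lambda$ and $V_l=\{h\in H:\theta_lh\in H\}$ for $1\le l\le r$. The set $V_0$ is invariant under translation by $h(\theta_l,1)$ for $h\in V_l$. Hence the average in \eqref{positive} equals
\[
\E_{u\in V_0,\,h_1\in V_1,\dots,h_r\in V_r}\prod_{i=1}^rf_i^S(\phi_i),\qquad
\phi_i=\psi_i(u)+\sum_{l\ne i}b_i(\theta_l-\theta_i)h_l .
\]
We apply Theorem \ref{counting} with $J=\{0,\dots,r\}$, the edges $E_i=J\setminus\{i\}$ for $1\le i\le r$, and
\[
g_{E_i}=C^{-1}f_i^S(\phi_i),\qquad \tilde g_{E_i}=C^{-1},\qquad \nu_{E_i}=\nu_i^S(\phi_i).
\]

Each average in \eqref{blowup} involves at most $r2^r\le4^r$ linear forms. They are pairwise non-proportional, because no two involve the same set of variables. By Lemma \ref{sieve}(2), the left side of \eqref{blowup} is at most $\eps(S)+o(1)$.

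The set $B_n(\Omega_i)$ is a coset of a Riemann--Roch space $G_i$. The subgroups $b_iH\subset\psi_i(H^2)$ and $b_i(\theta_l-\theta_i)V_l$, for $l\neq i$, lie in $G_i$. The groups $b_iH$ and $b_i(\theta_l-\theta_i)V_l$ are also Riemann--Roch spaces, and their divisors differ from that of $G_i$ by effective divisors whose degree is bounded in terms of $\theta_1,\dots,\theta_r$. So all these subgroups have index at most some $M$ independent of $S$, $\Lambda$ and $n$. Lemma \ref{cut} and Theorem \ref{gowers} give
\[
\|g_{E_i}-\tilde g_{E_i}\|_{\rm cut}\le M\|f_i^S-1\|_{U^r(B_n(\Omega_i))}\le\eps(S)+o(1).
\]

Take $\delta=C^{-r}/2$ in Theorem \ref{counting}. Choose $S$ large, then $\Lambda$, and then $n$ large. The average in \eqref{positive} is then at least $1/2$.
\end{proof}

\section{Rational points on fibrations}\label{points}

Let $\pi$ be as in Theorem \ref{main}. Choose the coordinate $t$ so that the fibre at infinity is smooth and geometrically integral. Let $\theta_1,\dots,\theta_r\in K$ be distinct points that include all those with a non-split fibre. The smooth locus of $X_{\theta_i}$ is non-empty, so it has a geometrically integral component over some finite Galois extension $L_i/K$.

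Let $W\subset\A^1\setminus\{\theta_1,\dots,\theta_r\}$ be a dense open set over which $\pi$ is smooth, and put $X^\circ=\pi^{-1}(W)$. We may take $W$ as small as we like. Let $\Sigma_0$ be a non-empty finite set of places outside which the $L_i$ are unramified, the $\theta_i$ are integral and their differences are units, and $\pi$ extends to a flat morphism $\mathcal X\to\PP^1$ from a smooth proper model.

\begin{lemma}\label{local}
After enlarging $\Sigma_0$, the following holds for all $v\notin\Sigma_0$ and $t\in W(K)$. If $v$ splits completely in $L_i$ for every $i$ with $v(t-\theta_i)>0$, then $X_t(K_v)\neq\emptyset$.
\end{lemma}

\begin{proof}
The fibres of $\mathcal X\to\PP^1$ are smooth and geometrically integral over a dense open set. After enlarging $\Sigma_0$, its complement lies in the disjoint union of the closures of finitely many closed points of $\PP^1_K$. Over such a point other than the $\theta_i$, the fibre contains a smooth geometrically integral open subscheme. Over $\theta_i$ it contains one after base change to $L_i$. Spread these subschemes out, enlarging $\Sigma_0$ again.

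Under our hypothesis, the fibre over the reduction of $t$ then contains a smooth geometrically integral open subscheme over the residue field of $v$. These subschemes lie in finitely many families of finite type. So for large $|v|$ they have a rational point, by the Lang--Weil estimate. Hensel's lemma lifts it to $X_t(K_v)$.
\end{proof}

Let $\cB\subset\Br(X^\circ)$ be the finite group of all sums of cyclic classes
\[
\beta=\sum_{i=1}^r(\chi_i,t-\theta_i),\qquad\chi_i\in\operatorname{Hom}(\Gal(L_i/K),\mathbb Q/\mathbb Z),
\]
and put $\cB_0=\cB\cap\Br(X)$. For $v\notin\Sigma_0$ and $P\in X^\circ(K_v)$ we have
\begin{equation}\label{invariant}
\inv_v\beta(P)=\sum_{i=1}^rv(t(P)-\theta_i)\,\chi_i(\Frob_v).
\end{equation}

\begin{lemma}\label{unram}
If $\beta\in\cB$ vanishes on $X^\circ(K_v)$ for all but finitely many $v$, then $\beta\in\cB_0$.
\end{lemma}

\begin{proof}
By purity, which holds for $p$-torsion as well \cite{Ce}, it suffices to show that $\beta$ extends over the generic point of every prime divisor $Y$ of $X$. This is clear unless $Y$ lies over some $\theta_i$ or over $\infty$. In the first case put $s=t-\theta_i$ and $\chi=\chi_i$. In the second put $s=1/t$ and $\chi=-\sum\chi_i$. Let $m$ be the order of $s$ along $Y$.

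The class $\beta-(\chi,s)$ extends over the generic point of $Y$. The class $(\chi,s)$ is split by an extension unramified along $Y$, so it has a Witt residue whatever its order. This residue is the restriction of $m\chi$ to $K(Y)$, and the class extends if the residue vanishes \cite[\S1.4 and \S3.6]{CTS}.

Suppose that the residue is non-zero. Let $K'$ be the separable closure of $K$ in $K(Y)$. Then $m\chi$ is non-zero on $K'$. By Chebotarev's theorem there are infinitely many places $v$ of $K$ with $m\chi(\Frob_v)\ne0$ that lie under a place $v'$ of $K'$ of relative degree one.

The closure of $Y$ in $\mathcal X$ has a dense open subscheme $\mathcal Y$ that is regular, meets no other component of the divisor of $s$, and maps to the curve with function field $K'$. The generic fibre of this map is geometrically irreducible. By Lang--Weil, for all but finitely many $v'$ as above, $\mathcal Y$ has a point $y$ over $v'$ with the same residue field as $v$.

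The completed local ring of $\mathcal X$ at $y$ is $\cO_v[[x_1,\dots,x_d]]$. Since $\mathcal Y$ is regular, its local equation $g$ is not in the square of the maximal ideal. So we can substitute elements of $\mathfrak m_v$ for the $x_l$ in such a way that $v(g)=1$. After a small perturbation this gives $P\in X^\circ(K_v)$ with $v(s(P))=m$. By \eqref{invariant}, $\inv_v\beta(P)=m\chi(\Frob_v)\ne0$. This happens for infinitely many $v$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(P_v)$ be an adelic point orthogonal to $\cB_0$, to be approximated at a finite set of places $\Sigma\supset\Sigma_0$. Enlarge $\Sigma$ so that $\cB_0$ vanishes on $X(K_v)$ for $v\notin\Sigma$. After a small perturbation we may assume $P_v\in X^\circ(K_v)$ for $v\in\Sigma$.

Every $P\in X^\circ(K_v)$ defines a character $\mathrm{ev}_P:\beta\mapsto\inv_v\beta(P)$ of $\cB$. Let $\Gamma$ be the group generated by those characters that arise in this way at infinitely many places. Since $\cB$ is finite, at all but finitely many places every $\mathrm{ev}_P$ lies in $\Gamma$. By Lemma \ref{unram}, the annihilator of $\Gamma$ is contained in $\cB_0$.

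The character $\sum_{v\in\Sigma}\mathrm{ev}_{P_v}$ kills $\cB_0$, so it belongs to $\Gamma$. Its negative is then a finite sum of characters $\mathrm{ev}_P$ taken at distinct places outside $\Sigma$. Add these places to $\Sigma$, with these points as the new $P_v$. We obtain
\[
\sum_{v\in\Sigma}\inv_v\beta(P_v)=0\qquad\text{for all }\beta\in\cB .
\]

Put $t_v=t(P_v)$. The last relation says that the idele with components $t_v-\theta_i$ at $\Sigma$, and $1$ elsewhere, has trivial Artin symbol in $\Gal(L_i/K)^{\rm ab}$. By class field theory there is $b_i\in K^\times$ such that $b_i(t_v-\theta_i)$ is a norm from $L_i\otimes K_v$ for $v\in\Sigma$, and $b_i$ is such a norm for $v\notin\Sigma$.

Let $S_0$ be the union of $\Sigma$ and the places where some $b_i$ is not a unit. Put $u_v=(t_v,1)$ for $v\in\Sigma$ and $u_v=(1,0)$ for $v\in S_0\setminus\Sigma$. Apply Theorem \ref{split} with any $v_0\in\Sigma$ to obtain $u=(x,y)$, and put $t=x/y$. There are three kinds of places.
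\begin{enumerate}
\item For $v\in\Sigma$, $t$ is close to $t_v$. So $t\in W(K)$, and by the implicit function theorem $X_t$ has a $K_v$-point close to $P_v$.
\item For $v\in S_0\setminus\Sigma$ we have $v(t)<0$. So $X_t(K_v)\neq\emptyset$ by Lemma \ref{local}.
\item For $v\notin S_0$, the inequality $v(t-\theta_i)>0$ implies $v(x-\theta_iy)>0$, and then $v$ splits completely in $L_i$. Again $X_t(K_v)\ne\emptyset$ by Lemma \ref{local}.
\end{enumerate}
This proves the first assertion.

For the second, choose $W$ so that all fibres over $W(K)$ satisfy the Hasse principle and weak approximation. Then $X(\A_K)^{\cB_0}\subset\overline{X(K)}$. The inclusions $\overline{X(K)}\subset X(\A_K)^{\Br}\subset X(\A_K)^{\cB_0}$ always hold.
\end{proof}

\begin{proof}[Proof of Corollary \ref{conic}]
By Tsen's theorem the morphism has a section over $\overline K$, so it is a fibration. All but finitely many fibres over $\PP^1(K)$ are products of Severi--Brauer varieties and smooth quadrics. These satisfy the Hasse principle and weak approximation, so Theorem \ref{main} applies.

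The finite group $\cB_0$ vanishes on $X(K_v)$ for $v$ outside a finite set $\Sigma$. If $X(K)\ne\emptyset$, it follows that $X(K)$ is dense in $\prod_{v\notin\Sigma}X(K_v)$. In particular it is Zariski dense.
\end{proof}

\begin{proof}[Proof of Corollary \ref{norms}]
Apply Theorem \ref{split} to the given local solutions, with $S_0$ large. Each $\psi_i(u)$ is a local norm from $L_i$ at $S_0$, since local norm groups are open. At any other place, either $\psi_i(u)$ is a unit or the place splits completely, so it is a local norm there too. By the Hasse norm theorem it is a global norm.
\end{proof}

\end{document}
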